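\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\db}{\bar\partial}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\cum}{\operatorname{cum}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Vandermonde integrals on the sphere]{\bf Vandermonde integrals on the sphere and the Zabrodin--Wiegmann expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $0<\beta\le 2$ we obtain a complete asymptotic expansion of the partition function of the Coulomb gas on the Riemann sphere with an arbitrary smooth background. The coefficient of $\log N$ is $-1/6$ and the constant term contains half the logarithm of the determinant of the Laplacian, as predicted in the physics literature. We also obtain a complete expansion of the one-point density and prove the sixth moment sum rule.
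\end{abstract}

\maketitle

\section{\bf Introduction.}

In \cite{BL}, Bloom and Levenberg proved a large deviation principle for point processes whose density is the square of a weighted Vandermonde determinant (see also \cite{Ber}). A basic ingredient is that the root asymptotics of the normalizing constants $Z_k$ are given by a weighted transfinite diameter (\cite{BL}, Proposition 3.1). In one variable this identifies the leading term of $\log Z_k$ with a logarithmic energy, and the exponent $2$ may be replaced by any $\beta>0$. The integral is then the partition function of the two-dimensional Coulomb gas. Physicists have predicted a complete expansion of its logarithm, with geometric coefficients. We prove this prediction on the Riemann sphere $\PP^1$ for $0<\beta\le2$.

Let $dA$ be Lebesgue measure on $\CC$ and $\sigma_0(z)=\pi^{-1}(1+|z|^2)^{-2}$. Let $\theta$ be a probability density such that $\theta/\sigma_0$ is smooth and positive on $\PP^1$, and let $Q(z)=\int\log|z-y|\,\theta(y)dA(y)$. For real $v\in C^\infty(\PP^1)$ set
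\begin{equation}\label{Zdef}
Z_N(\theta,v):=\frac1{N!}\int_{\CC^N}|VDM(x)|^\beta\prod_{j=1}^Ne^{-\beta NQ(x_j)-v(x_j)}\,\theta(x_j)^{1-\beta/4}dA(x_j),
\end{equation}
where $VDM(x)=\prod_{i<j}(x_j-x_i)$. With $k=N-1$, the number $N!\,Z_N(\theta,v)$ is the integral of the $\beta$-th power of the weighted Vandermonde determinant $|VDM_k^Q|$ of \cite{BL} against $\nu^{\otimes N}$, where $\nu=e^{-v-\beta Q}\theta^{1-\beta/4}dA$. Every smooth positive area form $\nu$ on $\PP^1$ arises in this way. The choice $v=0$ gives the one-component plasma on the sphere with the metric $\theta|dz|^2$. We write
$$I(\theta):=\iint\log\frac1{|x-y|}\,\theta(x)\theta(y)\,dA(x)dA(y)$$
for the logarithmic energy and
\begin{equation}\label{Ldef}
\mathcal L(\theta):=\frac1\pi\int\Bigl|\partial\log\frac\theta{\sigma_0}\Bigr|^2dA+4\int\sigma_0\log\frac\theta{\sigma_0}\,dA
\end{equation}
for the Liouville functional; here $\partial=\partial/\partial z$.

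\smallskip
The paper has three main results, each valid for all $0<\beta\le 2$.
\smallskip
\begin{enumerate}
\item Theorem \ref{main} gives the asymptotic expansion
\begin{equation}\label{expansion}
\begin{split}
\log Z_N(\theta,v)\sim{}&\frac\beta2I(\theta)N^2-\Bigl(1-\frac\beta4\Bigr)N\log N+\Bigl(f_\beta-\int v\theta\,dA\Bigr)N\\
&-\frac16\log N-\frac1{24}\mathcal L(\theta)+\frac1{\pi\beta}\int|\partial v|^2dA+C_\beta\\
&+\sum_{j\ge1}F_j(\theta,v)N^{-j},
\end{split}
\end{equation}
where $f_\beta$ and $C_\beta$ depend only on $\beta$. By Polyakov's formula \cite{OPS}, $-\frac1{24}\mathcal L(\theta)$ equals $\frac12\log\det'\Delta_\theta$ up to an absolute constant, $\Delta_\theta$ being the Laplacian of $\theta|dz|^2$.
\item Theorem \ref{density} gives a complete, uniform expansion of the one-point density. Its coefficients are local invariants of the metric, and we compute the first three. For $\beta=2$ this is the Tian--Catlin--Zelditch expansion of the Bergman function \cite{Zel}, \cite{MM}.
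\item Corollary \ref{sumrules} gives the moments of order $0,2,4,6$ of the truncated pair correlation function of the infinite gas.
\end{enumerate}

The term $-\frac16\log N$, which is independent of $\beta$, was conjectured by Jancovici, Manificat and Pisani \cite{JMP}. Zabrodin and Wiegmann \cite{ZW} derived the large $N$ expansion of the planar gas, including the determinant of the Laplacian, by a formal solution of the loop equation. The versions for closed surfaces, which describe Laughlin states in curved space, are due to Can, Laskin and Wiegmann \cite{CLW} and to Ferrari and Klevtsov \cite{FK}. The sixth moment was found by Kalinay, Marko\v s, \v Samaj and Trav\v enec \cite{KMST} by resumming the Mayer series.

For $\beta=2$ the integral is a determinant, and complete expansions are known; see \cite{KMMW} for closed surfaces and \cite{BKS} for radial weights in the plane. On the real line, complete expansions are known for all $\beta$ \cite{BG}. In two dimensions with $\beta\neq2$, the term of order $N$ was obtained by Lebl\'e and Serfaty \cite{LS}, and error bounds were given in \cite{BBNY}, \cite{AS} and \cite{Se}. These errors are positive powers of $N$. To our knowledge the term $\log N$ in (\ref{expansion}) was not previously established for any $\beta\ne2$, even on the round sphere.

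The proof begins by writing $|VDM|^\beta=|VDM|^2\,|VDM|^{\beta-2}$. For $\beta\le2$ the second factor is a positively curved metric, a device familiar from \cite{BP}, so the $L^2$ theory of $\db$ applies on $(\PP^1)^N$. Estimates for $\db$ were used to prove Poincar\'e inequalities for the planar gas by Chafa\"i \cite{Ch}, for $\beta=2$, and by Rosenzweig \cite{Ro}, for $\beta$ of order $1/N$. Boursier and Lebl\'e \cite{BoL} recently proved, with a Poincar\'e inequality among their tools, that the infinite planar gas has a unique equilibrium state for $0<\beta\le2$. We claim no novelty for this qualitative picture. Sections \ref{sec:decay} and \ref{sec:loc} give a quantitative form of it on the sphere, with self-contained proofs modelled on the method of Helffer and Sj\"ostrand \cite{HS}. What we need from them is that local statistics are determined by the local geometry, up to errors smaller than every power of $N$, even if the conformal coordinate or the number of points is changed.

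In section \ref{sec:density} we deduce the expansion of the density. Symmetry leaves one of the first coefficients undetermined. We compute it in section \ref{sec:loop} from the loop equation on a surface containing a flat cylinder; this is a rigorous version of the anomaly computation of \cite{CLW}. In section \ref{sec:Z} we integrate the density to find the dependence of $Z_N$ on $\theta$, and we add a point to find its dependence on $N$. We do not treat $\beta>2$ or gases with an edge, and we do not evaluate $f_\beta$ and $C_\beta$.

\section{\bf Preliminaries.}\label{sec:prelim}

We fix $0<\beta\le2$ and put
$$b:=\frac\beta2,\qquad \gamma:=\frac1b-\frac12,\qquad\hbox{so that}\quad b\gamma=1-\frac\beta4 .$$
We usually omit $dA$ from integrals. We write $d$ for spherical distance and $D(a,r)$ for a Euclidean disc. A {\it smooth density} is a function $\sigma$ on $\CC$ with $\sigma/\sigma_0\in C^\infty(\PP^1)$. Positivity of densities, and bounds on them, always refer to the quotient by $\sigma_0$ on all of $\PP^1$. Set
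$$U^\sigma(z):=\int\log|z-y|^2\sigma(y)dA(y),\qquad K_\sigma:=\frac1\pi\partial\db\log\sigma\quad(\sigma>0).$$
Then $\partial\db U^\sigma=\pi\sigma$ and $K_{\sigma_0}=-2\sigma_0$. The function $K_\sigma$ is a smooth density of mass $-2$.

\begin{definition}
A {\it system} is an integer $N$ together with a real function $w$ such that $w-(b(N-1)+2)\log(1+|z|^2)$ is smooth on $\PP^1$ and $\sigma:=(\pi b)^{-1}\partial\db w$ is positive. We set
$$Y[w]:=\frac1{N!}\int_{\CC^N}|VDM(x)|^\beta e^{-\sum_jw(x_j)},$$
and $\EE$ denotes expectation for the probability measure with density $p$ proportional to the integrand. A family of systems is {\it tame} if $C^{-1}\le\sigma/(N\sigma_0)\le C$. It is {\it regular} if in addition the functions $\sigma/(N\sigma_0)$ are bounded in $C^\infty(\PP^1)$.
\end{definition}

The density $\sigma$ has mass $N+2\gamma$, and $w=bU^\sigma$ up to a constant. Thus systems correspond to positive smooth densities of mass $N+2\gamma$. A M\"obius map $g$ satisfies $|g(x)-g(y)|^2=|x-y|^2|g'(x)g'(y)|$, so it carries the probability measure of $\sigma$ to that of $g_*\sigma$. In particular we may rotate any point of $\PP^1$ to $0$.

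If $\theta$ is as in the introduction and $\tau=N\theta$, then for large $N$
\begin{equation}\label{wtau}
w_\tau:=bU^\tau-b\gamma\log\tau
\end{equation}
defines a regular family, with $\sigma=\tau-\gamma K_\tau$ and $Y[w_\tau+v]=N^{b\gamma N}Z_N(\theta,v)$.

Constants may depend on $\beta$ and on the bounds defining a family, but not on $N$. A quantity is {\it negligible} if it is $O(N^{-m})$ for every $m$. We write $X(f)=\sum_jf(x_j)$. The correlation function $\rho_m$ is $N!/(N-m)!$ times the joint density of $x_1,\dots,x_m$. We put $\rho=\rho_1$ and $\rho^T(x,y)=\rho_2(x,y)-\rho(x)\rho(y)$, so that
\begin{equation}\label{neutral}
\int\rho^T(x,y)dA(y)=-\rho(x).
\end{equation}

The next lemma uses an idea of Ameur \cite{Am}; see also \cite{Th}.

\begin{lemma}\label{bounds}
For tame systems $\rho_m=O(N^m)$. Moreover $\rho_m/\sigma_0^{\otimes m}$ is H\"older continuous, with exponent $\min(\beta,1)$ and norm $O(N^{C_m})$.
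\end{lemma}

\begin{proof}
We work near $0$. Let $B=D(0,rN^{-1/2})$ with $r<1$, and $B^*=D(0,4N^{-1/2})$. On $B^*$ the function $w$ is the sum of a harmonic function and a function $u$ with $|u|+N^{-1/2}|\nabla u|\le C$. Hence, as a function of $x_1\in B^*$, we have $p=|s|^\beta e^{-u}$ with $s$ holomorphic and vanishing at the other points. The submean inequality gives
\begin{equation}\label{submean}
|s|^\beta\le CN\int_{B^*}p\,dA(x_1)\quad\hbox{on }D(0,2N^{-1/2}).
\end{equation}
If $x_1$ and another point both lie in $B$, the Schwarz lemma improves this bound at $x_1$ by a factor $Cr^\beta$. Let $n_B$ be the number of points in $B$. Integrating, we get
$$\EE\,n_B\le1+\EE[n_B1_{\{n_B\ge2\}}]\le 1+Cr^{\beta+2}\,\EE\,n_{B^*}.$$
Let $\Lambda\le N$ be the supremum of $\EE\,n_{B'}$ over all rotated copies $B'$ of $B$. Since $Cr^{-2}$ of them cover $B^*$, we have $\Lambda\le1+Cr^\beta\Lambda$. Thus $\Lambda\le2$ for a small fixed $r$, and (\ref{submean}) gives $\rho=O(N)$. The same argument applies to the conditional law given $m-1$ of the points, so $\rho_m=O(N^m)$ by induction. The H\"older bound follows from (\ref{submean}) and Cauchy's estimate for $s'$, after integration in the remaining variables.
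\end{proof}

We will use the H\"older bound as follows. Suppose a difference of correlation functions has negligible integral against all test functions that are supported in a given open set and have polynomially bounded Lipschitz norm. Testing against approximate identities of width $N^{-m}$ shows that the difference is pointwise negligible on compact subsets.

\section{\bf Decay of correlations.}\label{sec:decay}

For functions on $(\PP^1)^N$ we write $\Cov(F,G)=\EE[F\bar G]-\EE F\,\EE\bar G$ and $\|\db F\|^2=\EE\sum_i|\db_iF|^2$. Lengths are measured in the product of the spherical metrics.

\begin{theorem}\label{decay}
For tame systems there are $C,c>0$ with the following property. Let $F,G$ be symmetric Lipschitz functions and $A,B\subset\PP^1$ closed sets such that $\db_iF=0$ when $x_i\notin A$ and $\db_iG=0$ when $x_i\notin B$. Then
$$|\Cov(F,G)|\le\frac CN\,e^{-c\sqrt N\,d(A,B)}\,\|\db F\|\,\|\db G\|.$$
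\end{theorem}

\begin{proof}
The integer $N$ is fixed in this proof. For $\epsilon>0$ let
$$\phi_\epsilon(x):=\sum_iw(x_i)+(1-b)\sum_{i<j}\log\bigl(|x_i-x_j|^2+\epsilon(1+|x_i|^2)(1+|x_j|^2)\bigr).$$
This is the weight of a smooth metric on the line bundle $E=\mathcal O(N+1)^{\boxtimes N}$. Let $H=(H_{ij})$ be its complex Hessian in orthonormal frames of the factors. Each logarithm is plurisubharmonic and $b\le 1$. Also $\log|x-y|^2$ is pluriharmonic off the diagonal. Therefore
\begin{enumerate}
\item $H\ge c_1N$, with $c_1>0$ depending only on $\beta$ and the tameness constant;
\item for $i\neq j$ and $\delta'>0$, $H_{ij}\to0$ uniformly on $\{d(x_i,x_j)\ge\delta'\}$ as $\epsilon\to0$.
\end{enumerate}

We identify $E$-valued $(N,0)$-forms with their coefficients $u$, with squared norm a constant times $\int|u|^2e^{-\phi_\epsilon}$. The constant is chosen so that $VDM$ has norm one. Let $\EE_\epsilon$ and $\Cov_\epsilon$ refer to the probability density proportional to $|VDM|^2e^{-\phi_\epsilon}$. By monotone convergence this density tends to $p$ in $L^1$ as $\epsilon\to0$.

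The holomorphic forms are the polynomials of degree at most $N-1$ in each variable, and the alternating ones are the multiples of $VDM$. The function $u:=(F-\EE_\epsilon F)VDM$ is alternating and orthogonal to $VDM$. Since the Bergman projection commutes with permutations, $u$ is orthogonal to all holomorphic forms.

On $E$-valued $(N,1)$-forms the Bochner--Kodaira formula (see \cite{MM}, section 1.4) reads
\begin{equation}\label{BK}
\langle\Box\alpha,\alpha'\rangle=\langle\nabla^{0,1}\alpha,\nabla^{0,1}\alpha'\rangle+\langle H\alpha,\alpha'\rangle ,
\end{equation}
where $\Box=\db\db^*+\db^*\db$. By (1), $\Box$ is invertible. With $\alpha:=\Box^{-1}\db u$, Hodge theory gives $u=\db^*\alpha$. Hence
\begin{equation}\label{HSformula}
\Cov_\epsilon(F,G)=\langle\alpha,VDM\,\db G\rangle,\qquad\Box\alpha=VDM\,\db F .
\end{equation}
Write $\alpha=\sum\alpha_i$, where $\alpha_i$ is the component containing $d\bar x_i$. The connection preserves this splitting.

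We would like to multiply $\alpha_i$ by $e^{t_i}$, where $t_i:=c\sqrt N\,d(x_i,A)$. Because $H_{ij}$ is large near the diagonals, we first modify $t=(t_i)$ so that nearby points receive equal weights. Fix $\delta>0$ and let $t'\in\RR^N$ minimize
$$s\mapsto\frac12|s-t|^2+\delta\sum_{i<j}|s_i-s_j| .$$
The map $t\mapsto t'$ is the proximal map of a convex function, so it is $1$-Lipschitz. The condition for a minimum is $t_i-t_i'=\delta\sum_le_{il}$, where $e_{il}=-e_{li}\in[-1,1]$ and $e_{il}=1$ if $t_i'>t_l'$. Thus $|t_i-t_i'|\le N\delta$. If $t_i'>t_j'$, then $e_{il}\ge e_{jl}$ for all $l$ and $e_{ij}=1$, whence $t_i-t_j>2\delta$. So there is $\delta'>0$ such that
\begin{equation}\label{sticky}
d(x_i,x_j)<\delta'\quad\hbox{implies}\quad t_i'=t_j'.
\end{equation}

Let $m_i=e^{t_i'}$ and $M\alpha=\sum m_i\alpha_i$. The $m_i$ are Lipschitz functions on $(\PP^1)^N$ with $|\db m_i|^2\le Cc^2Nm_i^2$. We have the identities
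$$\Re\langle\nabla^{0,1}\alpha,\nabla^{0,1}M^2\alpha\rangle=\|\nabla^{0,1}M\alpha\|^2-\sum_i\bigl\||\db m_i|\,\alpha_i\bigr\|^2,$$
$$\Re\langle H\alpha,M^2\alpha\rangle=\langle HM\alpha,M\alpha\rangle-\frac12\sum_{i\ne j}\Re\langle(m_i-m_j)^2H_{ij}\alpha_j,\alpha_i\rangle .$$
By (2) and (\ref{sticky}), the last sum is $o(1)\|M\alpha\|^2$ as $\epsilon\to0$. Choose $c$ with $Cc^2\le c_1/4$. For small $\epsilon$, (\ref{BK}) with $\alpha'=M^2\alpha$ then gives
$$\frac{c_1N}2\|M\alpha\|^2\le\Re\langle M\Box\alpha,M\alpha\rangle,\qquad\hbox{so}\qquad\|M\alpha\|\le\frac2{c_1N}\|M(VDM\,\db F)\| .$$
Now $m_i\le e^{N\delta}$ when $x_i\in A$, and $m_i\ge e^{c\sqrt Nd(A,B)-N\delta}$ when $x_i\in B$. We insert these bounds in (\ref{HSformula}), let $\epsilon\to0$, and then let $\delta\to0$.
\end{proof}

Call a symmetric function {\it moderate} if its supremum and its Lipschitz constant are bounded by a fixed power of $N$. We write $\cum$ for joint cumulants.

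\begin{corollary}\label{cor}
The following hold for tame systems.
\begin{enumerate}
\item Let $F,G$ be moderate. Suppose that $F$ depends only on the points lying in a fixed compact set $A$, and that $G$ is holomorphic in $x_i$ whenever $x_i$ lies in a fixed neighborhood of $A$. Then $\Cov(F,G)$ is negligible. In particular $\rho^T(x,y)$ is negligible for $d(x,y)\ge\delta>0$.
\item Let $f_j$, $0\le j\le m$, be supported in spherical discs of radius $RN^{-1/2}$ centered at $a_j$, with $|f_j|+N^{-1/2}|\nabla f_j|\le1$. Then
$$|\cum(X(f_0),\dots,X(f_m))|\le C_{m,R}\exp\bigl(-c_m\sqrt N\max_{i,j}d(a_i,a_j)\bigr).$$
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) is immediate from Theorem \ref{decay} and Lemma \ref{bounds}. For (2), Lemma \ref{bounds} shows that all moments of the $X(f_j)$ are bounded, and that $\|\db F\|^2=O(N)$ for each product $F$ of them. The indices can be divided into two groups whose centers are at distance at least $m^{-1}\max d(a_i,a_j)$. The cumulant is a polynomial in the mixed moments, and it vanishes if each mixed moment is replaced by the product of the moments of its two groups. Theorem \ref{decay} bounds the error in each replacement.
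\end{proof}

In (1) it is enough that, for every $m$, the function $G$ be within $N^{-m}$ in $L^2$ of a moderate function with the stated property. We use this below.

\section{\bf Locality.}\label{sec:loc}

In this section we compare different systems. We begin with the effect of fixing one point.

\begin{lemma}\label{palm}
Let $(N+1,w)$ be tame. Let $\eta_0\le\sigma/2$ be a smooth radial probability density supported in $D(0,R_0N^{-1/2})$; such a density exists for a fixed $R_0$. Put
$$w^0:=w-bU^{\eta_0},\qquad g(z):=|z|^\beta e^{-bU^{\eta_0}(z)},\qquad G:=\prod_{j=1}^Ng(x_j).$$
Then $(N,w^0)$ is tame, with density $\sigma-\eta_0$; write $\EE^0$ for its expectation. We have $0\le G\le1$ and $\EE^0G\ge c>0$, and $G$ depends only on the points in $D(0,R_0N^{-1/2})$. Given that one point of $(N+1,w)$ is at $0$, the others have density $G/\EE^0G$ with respect to the law of $(N,w^0)$. Finally
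\begin{equation}\label{addone}
\rho(0)=e^{-w(0)}\,\frac{Y[w^0]}{Y[w]}\,\EE^0G .
\end{equation}
\end{lemma}

\begin{proof}
Since $\eta_0$ is radial, $U^{\eta_0}\ge\log|z|^2$, with equality outside $D(0,R_0N^{-1/2})$. Also $\int|\log g|=O(1/N)$, so Jensen's inequality and Lemma \ref{bounds} give $\EE^0G\ge c$. The remaining statements follow from the identity $|VDM(0,x)|^\beta=|VDM(x)|^\beta\prod|x_j|^\beta$.
\end{proof}

The function $G$ need not be Lipschitz. However, replacing $g$ by $\max(g,N^{-m-1})$ gives a moderate function within $N^{-m}$ of $G$ that depends on the same points. So $G$ may be treated as moderate in what follows.

\begin{proposition}\label{local}
Consider tame systems with $N$ and $\tilde N\in\{N,N+1\}$ points, whose densities $\sigma,\tilde\sigma$ agree on a fixed disc $D$ of radius at most $r_0$. Here $r_0>0$ depends only on $\beta$ and the tameness constant. Let $F$ be a moderate function of configurations which depends only on the points in a fixed compact set $A\subset D$. Then $\EE F-\tilde\EE F$ is negligible.
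\end{proposition}

\begin{proof}
We may take $F$ real. Suppose first that $\tilde N=N$. The function $v=\tilde w-w$ is smooth on $\PP^1$ and harmonic on $D$. After subtracting a constant, its $C^1$ norm is $O(N)$. Using a harmonic conjugate and a cutoff we can write $v=2\Re q$, where $q$ has $C^1$ norm $O(N)$ and is holomorphic near $A$. The systems $w+sv$, $0\le s\le 1$, are tame, and
$$\frac d{ds}\EE_sF=-\Cov_s(F,X(v))=-2\Re\Cov_s(F,X(q)).$$
This is negligible by Corollary \ref{cor}(1).

Now let $\tilde N=N+1$. Take a smooth $\psi$ with $0\le\psi\le1$ which equals $1$ off $D$ and vanishes on a smaller open disc containing $A$. By Lemma \ref{bounds}, $\tilde\EE X(\psi)\ge1$ if $r_0$ is small. By Corollary \ref{cor}(1), $\tilde\EE F$ differs negligibly from $\tilde\EE[FX(\psi)]/\tilde\EE X(\psi)$. This ratio is an average, over $y\in\operatorname{supp}\psi$, of the conditional expectation of $F$ given a point at $y$.

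By Lemma \ref{palm}, applied after a rotation, the conditional expectation is $\EE^y[FG_y]/\EE^yG_y$. Here $\EE^y$ belongs to a tame system of $N$ points whose density equals $\sigma$ on a fixed disc containing $A$, and $G_y$ depends only on points near $y$. By Corollary \ref{cor}(1) this differs negligibly from $\EE^yF$. By the first case $\EE^yF-\EE F$ is negligible, uniformly in $y$.
\end{proof}

\begin{proposition}\label{conformal}
Let $\varphi$ be a fixed biholomorphism defined near $a\in\CC$. Consider regular systems with $N$ points such that $\sigma=(\tilde\sigma\circ\varphi)|\varphi'|^2$ near $a$. Then for each $m$,
$$\rho_m(x_1,\dots,x_m)-\tilde\rho_m(\varphi(x_1),\dots,\varphi(x_m))\prod_j|\varphi'(x_j)|^2$$
is negligible for $x_1,\dots,x_m$ in a fixed neighborhood of $a$.
\end{proposition}

\begin{proof}
By M\"obius covariance we may assume $a=\varphi(a)=0$ and $\varphi'(0)=1$. Let $\chi$ be a cutoff equal to $1$ near $0$. For small $\delta$ the maps
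$$\Phi_s(z)=z+s\chi(z/\delta)(\varphi(z)-z),\qquad0\le s\le1,$$
are diffeomorphisms of $\PP^1$, holomorphic near $0$. The densities $\sigma_s=(\Phi_s)_*\sigma$ define regular systems $w_s=bU^{\sigma_s}$, and $\sigma_1=\tilde\sigma$ near $0$. By Proposition \ref{local} it suffices to show that $\frac d{ds}\EE_s[F\circ\Phi_s^{-1}]$ is negligible for real moderate $F$ depending only on points near $0$.

Pull the density of the system $w_s$ back by $\Phi_s$, differentiate its logarithm in $s$, and push forward again. With $\xi=\dot\Phi_s\circ\Phi_s^{-1}$, this shows that the derivative is the covariance of $F\circ\Phi_s^{-1}$ with
$$2b\Re\sum_{i<j}\frac{\xi(x_i)-\xi(x_j)}{x_i-x_j}+X(v),$$
where $v\circ\Phi_s=\partial_s(\log\operatorname{Jac}\Phi_s-w_s\circ\Phi_s)$. The function $v$ is smooth on $\PP^1$. It is harmonic near $0$, because there $\operatorname{Jac}\Phi_s=|\Phi_s'|^2$ and $\partial\db(w_s\circ\Phi_s)=\pi b\sigma$. So $X(v)$ contributes negligibly, as in the previous proof.

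The field $\xi$ is smooth, compactly supported and holomorphic near $0$. Hence the kernel in the double sum is bounded, and holomorphic in each variable near $0$. It is smooth except on a compact part of the diagonal not containing $(0,0)$. Cutting it off within distance $N^{-m}$ of that part makes the double sum moderate, and by Lemma \ref{bounds} changes it by $O(N^{3-m})$ in $L^2$. Corollary \ref{cor}(1) now applies.
\end{proof}

\begin{proposition}\label{flat}
There are functions $\rho_m^\infty$ on $\CC^m$, invariant under Euclidean motions, with the following property. If a tame system has $\sigma$ equal to a constant $t$ on $D(a,r)$, with $a$ bounded and $r$ fixed, then
$$t^{-m}\rho_m\bigl(a+u_1/\sqrt t,\dots,a+u_m/\sqrt t\bigr)-\rho_m^\infty(u_1,\dots,u_m)$$
is negligible for $|u_j|\le\delta\sqrt N$, with a fixed $\delta>0$. The radial function $h(u):=\rho_2^\infty(u,0)-(\rho_1^\infty)^2$ decays faster than any power of $|u|$.
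\end{proposition}

\begin{proof}
Fix tame reference systems with $N=1,2,\dots$ points and $\sigma=N$ on $D(0,1/2)$. After a dilation, the $(N+1)$-st also has $\sigma=N$ on this disc. By Proposition \ref{local}, the rescaled correlation functions of consecutive reference systems differ negligibly. They therefore converge, with negligible error. An affine map takes any system as in the statement to a tame system with $\sigma=N$ near $0$, and we apply Proposition \ref{local} again. The invariance follows by moving $a$ and by rotating about $a$. The decay of $h$ follows from Corollary \ref{cor}(1) on taking $N$ comparable to $|u|^2$.
\end{proof}

\section{\bf Expansion of the density.}\label{sec:density}

\begin{theorem}\label{density}
There are expressions $B_j(\sigma)$, $j\ge0$, depending only on $\beta$, such that for regular systems and every $m$,
\begin{equation}\label{Bexp}
\rho=\sum_{j=0}^mB_j(\sigma)+O(N^{-m})\quad\hbox{uniformly on }\PP^1 .
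\end{equation}
Each $B_j$ is a polynomial in $\sigma^{\pm1}$ and the derivatives of $\sigma$, has total order $2j$ in derivatives, satisfies $B_j(\lambda\sigma)=\lambda^{1-j}B_j(\sigma)$, and transforms as a density under holomorphic changes of coordinate. Moreover
\begin{equation}\label{B012}
B_0=\sigma,\qquad B_1=\gamma K_\sigma,\qquad B_2=\frac{a_2}\pi\,\partial\db\Bigl(\frac{K_\sigma}\sigma\Bigr),
\end{equation}
where $a_2=\gamma^2-\frac1{6\beta}$.
\end{theorem}

\begin{proof}
We prove everything except the value of $a_2$, which is found in Proposition \ref{anomaly}. By rotation it suffices to consider points $a$ with $|a|\le1$. Put $t=\sigma(a)$ and $u=\sqrt t\,(z-a)$.

\smallskip\noindent{\sl Step 1: Taylor expansion about a flat system.}
\smallskip

Fix $m$. Subtract from $w$ the function $\pi bt|z-a|^2$ and the harmonic monomials of degree at most $m+2$ in its Taylor series at $a$. Call the result $v_0$. Then
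$$v_0=\sum_{\substack{p,q\ge1\\3\le p+q\le m+2}}c_{pq}u^p\bar u^q+O\bigl(N^{-(m+1)/2}|u|^{m+3}\bigr),$$
with a corresponding bound on the gradient of the remainder, where
$$c_{pq}=\frac{\pi b\,\partial^{p-1}\db^{q-1}\sigma(a)}{p!\,q!\,t^{(p+q)/2}} .$$
Give $c_{pq}$ the weight $p+q-2$. A monomial $M$ in the $c_{pq}$ of total weight $|M|$ is $O(N^{-|M|/2})$.

Let $v=\chi((z-a)/\delta)v_0$, with $\chi$ a cutoff as before. For small $\delta$ the systems $w-v+sv$, $0\le s\le1$, are tame, since the second derivatives of $v$ are $O(\delta N)$. At $s=0$ the density is the constant $t$ near $a$. Let $f$ be a test function of $u$ supported in $|u|\le R$. Then
$$\frac{d^l}{ds^l}\EE_sX(f)=(-1)^l\cum_s(X(f),X(v),\dots,X(v)),$$
with $l$ copies of $X(v)$. We have $|v|+|\nabla_uv|\le CN^{-1/2}(1+|u|)^3$. Decompose $v$ by a partition of unity at unit scale in $u$. Corollary \ref{cor}(2) shows that the $l$-th derivative is $O(N^{-l/2}\|f\|_{C^1})$.

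Apply Taylor's formula at $s=0$ to order $m$, and in each term replace $v_0$ by the polynomial above. By the same bound, the total error is $O(N^{-(m+1)/2}\|f\|_{C^1})$. What remains are monomials in the $c_{pq}$, multiplied by cumulants of $X(f)$ and of cut-off monomials in $u,\bar u$ in the flat system. Decompose these cumulants by the partition of unity. Terms involving a piece outside $|u|\le N^{1/4}$ are negligible in total. By Proposition \ref{flat}, the other terms differ negligibly from the corresponding expressions formed with the $\rho^\infty_l$. The latter inherit the exponential bound of Corollary \ref{cor}(2), so their sum over all pieces converges. We conclude that
\begin{equation}\label{micro}
\int f(u)\,\frac{\rho(a+u/\sqrt t)}t\,dA(u)=\sum_{|M|\le m}M\,\Lambda_M(f)+O\bigl(N^{-(m+1)/2}\|f\|_{C^1}\bigr),
\end{equation}
where the distributions $\Lambda_M$ depend only on $M$ and $\beta$.

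\smallskip\noindent{\sl Step 2: Each $\Lambda_M$ is a polynomial.}
\smallskip

Let $f\in C_c^\infty(\CC)$ have vanishing moments of all orders $0,\dots,m$. Fix a positive smooth probability density $\theta$ and take $\sigma=n\theta$, $n=N+2\gamma$. For $\psi\in C^\infty_c(D(0,1))$, Taylor's formula for $\psi$ and $\int\rho=N$ give
$$\iint\psi(a)f(\sqrt n(z-a))\rho(z)\,dA(z)dA(a)=O(N^{-(m+1)/2}).$$
By (\ref{micro}) the left side also equals
$$\sum_{|M|\le m}n^{-|M|/2}\int\psi(a)M_\theta(a)\,\Lambda_M\bigl(f(\cdot/\sqrt{\theta(a)})\bigr)dA(a)+O(N^{-(m+1)/2}),$$
where $M_\theta$ is the monomial $M$ formed from $\theta$ in place of $\sigma$. Therefore, for each $j\le m$,
$$\sum_{|M|=j}M_\theta(0)\,\Lambda_M\bigl(f(\cdot/\sqrt{\theta(0)})\bigr)=0.$$
We may choose $\theta(0)=1$ and prescribe finitely many derivatives of $\theta$ at $0$ freely. Hence $\Lambda_M(f)=0$ whenever $|M|\le m$. A distribution which annihilates all such $f$ is a polynomial.

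\smallskip\noindent{\sl Step 3: The pointwise expansion.}
\smallskip

In (\ref{micro}) take $f$ to be an approximate identity of width $N^{-A}$, so that $\|f\|_{C^1}=O(N^{3A})$. First choose $A$ large and use the H\"older bound of Lemma \ref{bounds}; then choose $m$ much larger than $A$. We obtain the complete asymptotic expansion
$$\rho(a)\sim\sigma(a)\sum_M\Lambda_M(0)\,M .$$
Apply Proposition \ref{conformal} to densities $n\theta$ and $n\tilde\theta$ with $\theta=(\tilde\theta\circ\varphi)|\varphi'|^2$ near $a$, and compare powers of $n$. This shows that the terms of each weight transform as a density. The map $z\mapsto-z$ shows that the terms of odd weight vanish. We let $B_j$ be the sum of the terms of weight $2j$.

\smallskip\noindent{\sl Step 4: The first terms.}
\smallskip

Choose a holomorphic coordinate in which $\sigma(0)=1$ and $\partial^p\sigma(0)=0$ for $1\le p\le4$. In the remaining derivatives, the only rotation invariant monomial of order two is $\partial\db\sigma$. Those of order four are $(\partial\db\sigma)^2$ and $\partial^2\db^2\sigma$. Hence
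$$B_0=a_0\sigma,\qquad B_1=a_1K_\sigma,\qquad B_2=\frac{a_2}\pi\partial\db\Bigl(\frac{K_\sigma}\sigma\Bigr)+a_2'\frac{K_\sigma^2}\sigma$$
for some constants. For $\sigma=n\sigma_0$, rotation invariance gives exactly $\rho=(n-2\gamma)\sigma_0$, while $K_\sigma=-2\sigma_0$. Thus $a_0=1$, $a_1=\gamma$ and $a_2'=0$.
\end{proof}

In particular $\rho_1^\infty=1$. For the systems (\ref{wtau}) we substitute $\sigma=\tau-\gamma K_\tau$ in (\ref{Bexp}). The terms of order one cancel, and we find
\begin{equation}\label{tauexp}
\rho\sim\tau+\frac{a_2-\gamma^2}\pi\,\partial\db\Bigl(\frac{K_\tau}\tau\Bigr)+\sum_{j\ge3}A_j(\theta)N^{1-j},\qquad\tau=N\theta,
\end{equation}
where the $A_j$ are polynomials in $\theta^{\pm1}$ and the derivatives of $\theta$.

\section{\bf The loop equation and sum rules.}\label{sec:loop}

We keep the notation $a_0=1$, $a_1=\gamma$, and we let $h$ be as in Proposition \ref{flat}.

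\begin{lemma}\label{moments}
We have $\int h=-1$ and
$$\int|u|^{2l}h(u)\,dA(u)=-\frac{(l!)^2a_{l-1}}{b\pi^l},\qquad l=1,2,3.$$
\end{lemma}

\begin{proof}
Take regular systems $w$ with $\sigma=N$ near $0$. Then $\rho^T(0,y)$ differs negligibly from $N^2h(\sqrt Ny)$ near $0$ and is negligible elsewhere. So (\ref{neutral}) gives the first identity.

Let $v=N\chi(z)|z|^{2l}$, with $\chi$ a cutoff equal to $1$ near $0$. For small $|s|$ the systems $w+sv$ are regular. Since $v(0)=0$,
$$\partial_s\rho_s(0)\big|_{s=0}=-\int\rho^T(0,y)v(y)\,dA(y)=-N^{2-l}\int|u|^{2l}h$$
up to a negligible error. The second derivative $\partial_s^2\rho_s(0)$ is bounded by a power of $N$. Taking difference quotients with step $N^{-m}$, we may therefore differentiate (\ref{Bexp}) in $s$. At the constant density $N$, the linearization of $B_j$ for $j\le2$ is $a_j(\partial\db/\pi N)^j$. We apply it to $\partial\db v/(\pi b)$ and use $(\partial\db)^l|z|^{2l}=(l!)^2$. At $0$ the terms with $j<l-1$ vanish and those with $j\ge l$ are $O(N^{1-l})$. The term $j=l-1$ equals $N^{2-l}(l!)^2a_{l-1}/(b\pi^l)$.
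\end{proof}

\begin{proposition}\label{anomaly}
$a_2-\gamma^2=-\dfrac1{12b}$.
\end{proposition}

\begin{proof}
Let $\theta$ be a positive smooth radial probability density equal to $c_0|z|^{-2}$ for $1/2\le|z|\le3$. Consider the system (\ref{wtau}) with $\tau=N\theta$. On this annulus $K_\tau=0$, and in the coordinate $\zeta=\log z$ the density $\sigma=\tau$ is the constant $t=c_0N$.

Let $s=\Re\zeta$ and $\xi(z)=z\chi(s)$, where now $\chi$ is a smooth function of $s$ equal to $1$ for $|z|\le1$ and to $0$ for $|z|\ge2$. The identity $\sum_i\int\partial_i(\xi(x_i)p)=0$ is the loop equation
$$\frac b2\iint k\rho_2+\int\rho\,(\partial\xi-\xi\,\partial w_\tau)=0,\qquad k(x,y):=\frac{\xi(x)-\xi(y)}{x-y}.$$
Write $\rho_2=\rho\otimes\rho+\rho^T$ and $k=\frac12(\partial\xi(x)+\partial\xi(y))+\tilde k$. Using (\ref{neutral}), (\ref{wtau}) and $1-b/2=b\gamma$, we obtain
\begin{equation}\label{loop}
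b\int\xi\rho\,\partial U^{\rho-\tau}+b\gamma\int\rho\,(\partial\xi+\xi\,\partial\log\tau)+\frac b2\iint\tilde k\rho^T=0 .
\end{equation}
We find the limit of each term as $N\to\infty$.

Since $\rho=\tau+O(1/N)$ and $\int\partial(\tau\xi)=0$, the second term tends to $0$.

Put $\psi=(a_2-\gamma^2)K_\tau/\tau$. By (\ref{tauexp}), $\partial U^{\rho-\tau}=\partial\psi+O(N^{-2})$. On the support of $\xi$ the function $\psi$ vanishes for $|z|\ge1/2$. Let $\ell=z\,\partial\log\tau$. The first term of (\ref{loop}) is, up to $O(1/N)$,
$$b\int_{|z|<1}\tau z\,\partial\psi=-b(a_2-\gamma^2)\int_{|z|<1}(1+\ell)K_\tau .$$
The function $\ell$ is radial and $\ell(r)=\int_{|z|<r}K_\tau$. It goes from $0$ to $-1$, so the last integral equals $\int_0^{-1}(1+\ell)d\ell=-\frac12$. Thus the first term tends to $\frac b2(a_2-\gamma^2)$.

The kernel $\tilde k$ is bounded. It vanishes if $|x|,|y|\le1$ or if $|x|,|y|\ge2$. By Corollary \ref{cor}(1), only pairs $x=e^\zeta$, $y=e^{\zeta'}$ in the annulus with $|\zeta-\zeta'|<\delta$ contribute to the third term. By Propositions \ref{conformal} and \ref{flat}, for these pairs we may replace $\rho^T$, expressed in the coordinate $\zeta$, by $t^2h(\sqrt t\,\lambda)$, where $\lambda=\zeta-\zeta'$. Since $\partial\xi=\chi+\chi'/2$ and $(x+y)/(x-y)=\coth(\lambda/2)$,
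$$\tilde k=\frac{\chi(s)-\chi(s-\Re\lambda)}2\coth\frac\lambda2-\frac{\chi'(s)+\chi'(s-\Re\lambda)}4 .$$
For fixed $\lambda$, the integral of $\tilde k$ over the cylinder $\zeta\in\CC/2\pi i{\mathbb Z}$ is
$$\pi\Bigl(1-\Re\lambda\,\coth\frac\lambda2\Bigr).$$
Now $\coth(\lambda/2)=2/\lambda+\lambda/6+\cdots$, with higher odd powers of $\lambda$ following. So the mean of the last expression over a circle $|\lambda|=r<\delta$ is exactly $-\pi r^2/12$. As $h$ is radial, Lemma \ref{moments} shows that the third term of (\ref{loop}) tends to
$$-\frac b2\cdot\frac\pi{12}\int|u|^2h=\frac1{24}.$$
Hence $\frac b2(a_2-\gamma^2)+\frac1{24}=0$.
\end{proof}

This completes the proof of Theorem \ref{density}. Inserting the values of $a_0,a_1,a_2$ in Lemma \ref{moments} gives the following. The last identity is the formula of \cite{KMST}.

\begin{corollary}\label{sumrules}
For $0<\beta\le2$ we have $\int h=-1$ and
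$$\int|u|^2h=-\frac2{\pi\beta},\qquad\int|u|^4h=\frac{4(\beta-4)}{\pi^2\beta^2},\qquad\int|u|^6h=\frac{6(\beta-6)(8-3\beta)}{\pi^3\beta^3}.$$
\end{corollary}

\section{\bf Expansion of the partition function.}\label{sec:Z}

\begin{theorem}\label{main}
Let $0<\beta\le2$. There are constants $f_\beta,C_\beta$ and functionals $F_j(\theta,v)$, $j\ge1$, such that (\ref{expansion}) holds. Precisely, for every $m\ge0$ the error on stopping the sum at $j=m$ is $O(N^{-m-1})$. This is uniform when $\log(\theta/\sigma_0)$ and $v$ range over bounded subsets of $C^\infty(\PP^1)$.
\end{theorem}

\begin{proof}
We use (\ref{Ldef}) to define $\mathcal L(\tau)$ for positive smooth densities of any mass. Then $\mathcal L(N\theta)=\mathcal L(\theta)+4\log N$, and integration by parts gives
\begin{equation}\label{Lvar}
\mathcal L(e^g\tau)-\mathcal L(\tau)=-2\int gK_\tau+\frac1\pi\int|\partial g|^2,\qquad g\in C^\infty(\PP^1).
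\end{equation}
For $\tau$ of mass $N$ put
$$S(\tau):=-\frac b2\int\tau U^\tau-\frac1{24}\mathcal L(\tau),\qquad R_N(\tau):=\log Y[w_\tau]-S(\tau).$$
Since $Y[w_{N\theta}]=N^{b\gamma N}Z_N(\theta,0)$, the theorem for $v=0$ is the assertion that $R_N(N\theta)\sim f_\beta N+C_\beta+\sum_{j\ge1}F_j(\theta,0)N^{-j}$.

\smallskip\noindent{\sl Step 1: Dependence on $\theta$.}
\smallskip

Let $\tau=N((1-s)\sigma_0+s\theta)$ and denote $\partial_s$ by a dot. Then $\int\dot\tau=0$ and
$$\frac d{ds}\log Y[w_\tau]=-\int\rho\,\Bigl(bU^{\dot\tau}-b\gamma\frac{\dot\tau}\tau\Bigr).$$
We insert (\ref{tauexp}). The term $\tau$ contributes $-b\int\tau U^{\dot\tau}$, which is the derivative of $-\frac b2\int\tau U^\tau$. By Proposition \ref{anomaly}, the next term paired with $-bU^{\dot\tau}$ contributes
$$\frac1{12\pi}\int U^{\dot\tau}\,\partial\db\Bigl(\frac{K_\tau}\tau\Bigr)=\frac1{12}\int\frac{\dot\tau}\tau K_\tau=-\frac1{24}\frac d{ds}\mathcal L(\tau),$$
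where we used (\ref{Lvar}). All other contributions are multiples of $N^{-j}$ with $j\ge1$. Integrating in $s$, and writing $r_N:=R_N(N\sigma_0)$, we get
\begin{equation}\label{fixedN}
R_N(N\theta)\sim r_N+\sum_{j\ge1}E_j(\theta)N^{-j}
\end{equation}
uniformly for bounded $\log(\theta/\sigma_0)$. Each $E_j$ is an integral, over $s$ and $\PP^1$, of an expression polynomial in $U^{\theta-\sigma_0}$, in $((1-s)\sigma_0+s\theta)^{-1}$ and in derivatives of $\theta$. So if $\theta$ depends smoothly on parameters, then $E_j(\theta)$ does too.

\smallskip\noindent{\sl Step 2: Adding a point.}
\smallskip

Choose positive smooth probability densities $\theta_x$, depending smoothly on $x\in[\frac12,2]$, with $\theta_x=x$ on $D(0,\frac14)$. Fix a small $r$ and a smooth radial probability density $\eta$ supported in $D(0,r/2)$. For $x=t/(N+1)\in[\frac12,2]$ let $\tau=(N+1)\theta_x$, so that $\tau=t$ on $D(0,\frac14)$. Define
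$$D_N(t):=R_{N+1}(\tau)-R_N(\tau-\eta).$$

\smallskip\noindent{\sl Claim: $D_{N+1}(t)-D_N(t)$ is negligible.}
\smallskip

Apply Lemma \ref{palm} to $w=w_\tau$, with $\eta_0$ chosen as a function of $t$ alone. Since $\eta$ and $\eta_0$ are radial, the function
$$v_t:=w^0-w_{\tau-\eta}=b(U^\eta-U^{\eta_0})+b\gamma\log(1-\eta/t)$$
is supported in $D(0,r/2)$. It depends only on $t$. Let $\EE_s$ belong to the tame system $w_{\tau-\eta}+sv_t$ of $N$ points. By (\ref{addone}),
\begin{align*}
\log Y[w_\tau]-\log Y[w_{\tau-\eta}]={}&-bU^\tau(0)+b\gamma\log t-\log\rho(0)\\
&+\log\EE_1G-\int_0^1\EE_sX(v_t)\,ds .
\end{align*}
On the other hand, $U^\tau-\pi t|z|^2$ is harmonic on $D(0,\frac14)$, so $\int\eta U^\tau=U^\tau(0)+\pi t\int|z|^2\eta$. Also $K_\tau=0$ on that disc. With (\ref{Lvar}), this shows that
$$S(\tau)-S(\tau-\eta)=-bU^\tau(0)+(\hbox{a function of }t\hbox{ alone}).$$
The term $-bU^\tau(0)$ therefore cancels in $D_N(t)$.

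By Proposition \ref{flat}, $\rho(0)-t$ is negligible. The functions $G$ and $X(v_t)$ involve only the points in $D(0,r/2)$, and they do not depend on $N$. On $D(0,r)$ the density of the system $\EE_s$ depends only on $t$ and $s$. For large $N$ the tameness constant is independent of $r$, so we may assume $r\le r_0$. Proposition \ref{local} now shows that $\EE_1G$ and $\EE_sX(v_t)$ change negligibly when $N$ is replaced by $N+1$ with $t$ fixed. Since $\EE_1G\ge c$, the claim follows.

\smallskip\noindent{\sl Step 3: Dependence on $N$.}
\smallskip

We have $\tau-\eta=N(\theta_x+(\theta_x-\eta)/N)$. Apply (\ref{fixedN}) to both terms of $D_N(t)$ and expand in powers of $1/N$. The terms of order $1/N$ cancel, so
$$D_N(t)\sim r_{N+1}-r_N+\sum_{j\ge2}e_j\Bigl(\frac t{N+1}\Bigr)N^{-j},$$
with $e_j$ smooth on $[\frac12,2]$. Take $t=N+1$ and use the claim:
$$r_{N+2}-2r_{N+1}+r_N\sim\sum_{j\ge2}\Bigl(e_j(1)N^{-j}-e_j\Bigl(\frac{N+1}{N+2}\Bigr)(N+1)^{-j}\Bigr).$$
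The right side is an asymptotic series in $1/N$ which begins with $N^{-3}$. Summing twice by the Euler--Maclaurin formula gives
$$r_N\sim f_\beta N+C_\beta+\sum_{j\ge1}c_jN^{-j}$$
for some constants $f_\beta,C_\beta,c_j$. With (\ref{fixedN}), this proves the theorem for $v=0$.

\smallskip\noindent{\sl Step 4: Dependence on $v$.}
\smallskip

For large $N$ the systems $w_{N\theta}+sv$, $0\le s\le1$, are regular, with $\sigma=N\theta-\gamma K_\theta+s\,\partial\db v/(\pi b)$. By Theorem \ref{density}, their one-point densities have uniform expansions in integer powers of $N$, beginning with
$$\rho_s=N\theta+\frac s{\pi b}\partial\db v+O(1/N).$$
Hence $\log Z_N(\theta,v)-\log Z_N(\theta,0)=-\int_0^1\int v\rho_s\,dA\,ds$ has such an expansion. It begins with $-N\int v\theta+\frac1{\pi\beta}\int|\partial v|^2$.
\end{proof}

\begin{remark}
For $\beta=2$ and $\theta=\sigma_0$ the monomials are orthogonal, and
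$$Z_N(\sigma_0,0)=\pi^{N/2}\prod_{j=0}^{N-1}\frac{j!\,(N-1-j)!}{N!}.$$
The asymptotics of the Barnes function give
\begin{align*}
\log Z_N(\sigma_0,0)={}&-\tfrac12N^2-\tfrac12N\log N+\tfrac12N\log(2\pi^2)\\
&-\tfrac16\log N+2\zeta'(-1)-\tfrac1{12}+o(1),
\end{align*}
in agreement with (\ref{expansion}), since $I(\sigma_0)=-\frac12$ and $\mathcal L(\sigma_0)=0$. Similarly $h(u)=-e^{-\pi|u|^2}$ for $\beta=2$, in agreement with Corollary \ref{sumrules}.
\end{remark}

\begin{remark}
The hypothesis $\beta\le2$ is used only in the proof of Theorem \ref{decay}, to ensure that $\phi_\epsilon$ is plurisubharmonic. That proof also uses, through (\ref{sticky}), the fact that $VDM$ vanishes only when two points coincide. This fails for the Vandermonde determinants of \cite{BL} in $\CC^n$, $n\ge2$, and we make no claim in that case.
\end{remark}

\end{document}
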